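\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,parskip}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{thm}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem*{question}{Question}
\numberwithin{equation}{subsection}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\bG}{\mathbf G}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\cG}{\mathcal G}
\newcommand{\sX}{\mathsf X}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Epi}{Epi}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}

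\title[Unramified Covers with Lie Type Monodromy]{Unramified Covers of Arbitrary Curves in Characteristic $p$ with Monodromy of Lie Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth projective curve over an algebraically closed field of characteristic $p$. We study which finite groups of order divisible by $p$ are quotients of $\pi_1(X)$, making no genericity or ordinarity assumption on $X$. Let $G$ be a finite group of Lie type in characteristic $\ell\ne p$, with $p$ large in terms of the rank and $\ell$ outside a very sparse set. We show that $G$ is the Galois group of an unramified cover of \emph{every} curve of sufficiently large genus. For $p\ge5$ and $G=\SL_2(\F_\ell)$, we treat every curve of each genus $g\ge2$, for all $\ell$ outside an explicit sparse set. The main tool is a congruence between the numbers of covers in characteristic $0$ and in characteristic $p$, proved by twisting the covers that have bad reduction.
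\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Covers of a Given Curve}
Let $k$ be an algebraically closed field of characteristic $p>0$, and let $X$ be a smooth projective connected curve of genus $g\ge2$ over $k$. Write $\Gamma_g$ for the fundamental group of a closed orientable surface of genus $g$. Grothendieck constructed a surjection $\widehat\Gamma_g\to\pi_1(X)$ which is an isomorphism on maximal prime-to-$p$ quotients, and a similar surjection onto the tame fundamental group of a punctured curve \cite[X, XIII]{SGA1}.

Bell, Booher, Chen, and Liu \cite{BBCL} ask which finite quotients survive this passage to characteristic $p$. They realize infinitely many alternating and symmetric groups by tame three-point covers. Since $\pi_1(X)$ is a quotient of the tame fundamental group of every open subcurve of $X$, the most demanding case of their problem is the one with no branch points.

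\begin{question}
Which finite groups of order divisible by $p$ are quotients of $\pi_1(X)$ for every curve $X$ of genus $g$ over $k$?
\end{question}

The group $\Z/p\Z$ is not one of them, because there are curves of $p$-rank zero in every genus. More generally, whether a group with a normal Sylow $p$-subgroup occurs depends on generalized Hasse--Witt invariants of $X$ \cite{PS}. For the \emph{generic} curve of genus $g$, Stevenson and Sa\"idi showed by patching that all groups with $g$ generators occur \cite{Ste,Sai}. This gives no information about a given curve, and by a theorem of Tamagawa every curve over $\ol\F_p$ does lose some of the covers of the generic curve \cite{Tam}. The good reduction criterion of Raynaud and Obus \cite{Ray99,Obus} applies to three-point covers with cyclic Sylow $p$-subgroup whose field of definition has little ramification. See \cite{HOPS} for a survey. To our knowledge, no nonabelian simple group of order divisible by $p$ was known to occur over all curves of large genus.

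In this paper we prove that a large class of simple groups does. By a \emph{group of Lie type of rank $n$ over $\F_q$} we mean $G=\bG(\F_q)$, where $\bG$ is a simply connected, absolutely almost simple algebraic group over $\F_q$ of absolute rank $n$. Examples are $\SL_{n+1}(\F_q)$, $\mathrm{SU}_{n+1}(\F_q)$, and $E_8(\F_q)$. For a prime $\ell\ne p$, let $e$ be the order of $\ell$ modulo $p$, let $\Phi_e$ be the $e$th cyclotomic polynomial, and put
\[
M(\ell):=\text{the largest divisor of $\Phi_e(\ell)$ that is prime to $p$}.
\]

\begin{thmA}\label{thm:A}
For every $n$ there is a constant $c(n)$ with the following property. Let $p>c(n)$, and let $\ell\ge5$ be a prime different from $p$ with $M(\ell)>c(n)$. Let $G$ be a group of Lie type of rank $n$ over any finite field of characteristic $\ell$. Then $G$ is a quotient of $\pi_1(X)$ for every curve $X$ over $k$ whose genus is sufficiently large in terms of $G$. The same holds for any finite direct product of the corresponding simple groups $G/Z(G)$.
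\end{thmA}

For fixed $p$ and $n$, the condition $M(\ell)>c(n)$ excludes only $O(\log T)$ primes $\ell\le T$, as it fails only when $\Phi_e(\ell)=bp^a$ with $b\le c(n)$. The Sylow $p$-subgroup of $G$ need not be cyclic, and $X$ may be supersingular.

Over prime fields, and at the cost of a larger exceptional set, the bound on the genus depends only on the rank.

\begin{thmA}\label{thm:B}
For every $n$ there are $g(n)$ and $\varepsilon(n)>0$ with the following property. Let $p>c(n)$ and $g\ge g(n)$. There is a set of primes $\mathcal E=\mathcal E(n,p,g)$, with $O(T^{1-\varepsilon(n)})$ elements up to $T$, such that for $\ell\notin\mathcal E$ every group of Lie type of rank $n$ over $\F_\ell$ is a quotient of $\pi_1(X)$ for every curve $X$ of genus $g$ over $k$.
\end{thmA}

In rank one we can treat every genus, with explicit constants.

\begin{thmA}\label{thm:C}
Let $p\ge5$, and let $X$ be any curve of genus $g\ge2$ over $k$. Then $\SL_2(\F_\ell)$ is a quotient of $\pi_1(X)$ for every prime $\ell\ne p$ that is not of the form $bp^a\pm1$ with $a\ge1$ and $b\le120^{2g}$.
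\end{thmA}

The covers in \cite{BBCL} have good reduction because they come from a moduli problem. We do not construct any particular cover. Instead we show that the covers with \emph{bad} reduction fall into packets of highly divisible size, and that the total number of covers in characteristic $0$ lacks this divisibility.

\begin{defn}
Let $M$ be a positive integer prime to $p$. A finite group $H$ is \emph{$M$-twistable} if, for every nontrivial $p$-subgroup $Q\le H$, there is an abelian subgroup of $C_H(Q)$ which is normalized by $N_H(Q)$ and has order divisible by $M$.
\end{defn}

\begin{thmA}\label{thm:D}
Let $H$ be an $M$-twistable finite group. For every curve $X$ of genus $g\ge2$ over $k$,
\[
|\Hom(\pi_1(X),H)|\equiv|\Hom(\Gamma_g,H)|\pmod{M^{2g-1}}.
\]
\end{thmA}

The idea is as follows. A cover with bad reduction has a nontrivial inertia group $Q$ along the special fiber, and there its structure group reduces to $N_H(Q)$. We twist it by torsors under the abelian group attached to $Q$, leaving the cover unchanged over every residue disc. These torsors come from characteristic $p$ and have degree prime to $p$. Their number is therefore governed by an Euler characteristic, and no Hasse--Witt invariant appears. In a group of Lie type the abelian group is a torus, whose order is divisible by $\Phi_e(\ell)$ once it is divisible by $p$.

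\begin{remark}
Separating a cover into a part with group $N_H(Q)$ and parts lying over residue discs goes back to the auxiliary covers of Raynaud \cite{Ray99} and Wewers \cite{Wew}. Regluing such pieces is rigid patching, as in \cite{Ray94}. We pass from homomorphisms to surjections by Hall's M\"obius inversion \cite{Hall}. The new ingredients are the prime-to-$p$ twisting and its use to prove existence.
\end{remark}

\begin{remark}
These results do not answer the Question completely. We prove nothing about alternating groups of large degree, about groups of Lie type in characteristic $p$, or about primes $p$ that are small compared to the rank. We have not computed $c(n)$. The genus bound in Theorem~\ref{thm:A} is ineffective because it uses the Subspace Theorem.
\end{remark}

\subsection{Organization of the paper}
In \S\ref{sec:twist} we prove Theorem~\ref{thm:D}; this is the only section that uses geometry. In \S\ref{sec:lie} we deduce a congruence for surjections onto groups of Lie type, analyze the count in characteristic $0$, and prove Theorem~\ref{thm:A}. In \S\ref{sec:fixed} we fix the genus and prove Theorems~\ref{thm:B} and~\ref{thm:C}. A calculation for $\SL_2$ is deferred to the Appendix.

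\subsection{Notation and Conventions}
Curves over $k$ are smooth, projective, and connected. Homomorphisms and cocycles on profinite groups are continuous. Torsors need not be connected. We write $\Epi(\cdot,\cdot)$ for the set of surjective homomorphisms, not taken up to conjugacy. The \emph{codegree} of $\psi\in\Irr(H)$ is the integer $|H|/\psi(1)$. Throughout, $\kappa:=2g-2$.

\section{Twisting covers with bad reduction}\label{sec:twist}

We lift $X$ to characteristic $0$ and sort the covers of the lift by their behavior at a single point of its Berkovich analytification.

\subsection{The Gauss point}
Let $\mathcal X$ be a smooth projective lift of $X$ to the Witt vectors of $k$. Let $K_0$ be their fraction field, $K$ the completion of $\ol{K_0}$, and $\sX$ the analytification of $\mathcal X_K$. We use the following standard facts \cite{Ber90,Ber93,BPR}.

\begin{enumerate}
\item Finite \'etale covers of $\sX$ are the same as those of $\mathcal X_K$. They are classified by a group $\Pi\cong\widehat\Gamma_g$.
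\item A unique point $\xi\in\sX$ reduces to the generic point of $X$. Its complement is the disjoint union of the open residue discs $D_P$, for $P\in X(k)$. A basis of neighborhoods of $\xi$ is given by the connected open sets
\begin{equation}\label{eq:nbhd}
\Omega=\sX-\bigcup_{P\in S}B_P,
\end{equation}
where $S\subset X(k)$ is finite and each $B_P\subset D_P$ is a closed disc.
\item Germs at $\xi$ of finite \'etale covers are equivalent to finite \'etale algebras over the completed residue field $\mathcal H(\xi)$ \cite[Theorem 3.4.1]{Ber93}.
\item At a point $v$ of type $2$ on a smooth analytic curve, the branches (tangent directions) correspond functorially to the places over $k$ of the residue field of $\mathcal H(v)$.
\end{enumerate}

Let $\cD$ be the absolute Galois group of $\mathcal H(\xi)$, and let $\cI\subset\cD$ be its inertia subgroup. The value group of $\mathcal H(\xi)$ is divisible, so $\cI$ is a pro-$p$ group. The quotient $\cG:=\cD/\cI$ is the absolute Galois group of $k(X)$. We take our base point over $\xi$, which gives a homomorphism $\cD\to\Pi$. For a homomorphism $\rho$ on $\Pi$, we write $\rho|_\cD$ for the composite. Fix a finite group $H$.

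\begin{lemma}\label{lem:good}
A homomorphism $\rho:\Pi\to H$ factors through the specialization map $\Pi\to\pi_1(X)$ if and only if $\rho|_\cD$ is trivial on $\cI$.
\end{lemma}

\begin{proof}
If $\rho$ factors, its torsor extends to an \'etale torsor over the integral model, so it is unramified at $\xi$. Conversely, suppose it is unramified at $\xi$. The torsor is defined over a finite extension $L$ of $K_0$. As $L$ grows, its inertia group at the generic point of the special fiber decreases, and eventually equals $\rho(\cI)=1$. For such $L$, purity of the branch locus on the regular scheme $\mathcal X_{\mathcal O_L}$ shows that the torsor extends to an \'etale torsor. Since $\pi_1(\mathcal X_{\mathcal O_L})=\pi_1(X)$, the lemma follows.
\end{proof}

\subsection{Regluing}
A homomorphism $\delta:\cD\to H$ determines a germ $Z_\delta$ of an $H$-torsor at $\xi$. Define the finite set
\[
E(\delta):=\{\rho\in\Hom(\Pi,H):\rho|_\cD=\delta\}.
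\]
We say that $\delta$ and $\delta'$ are \emph{locally isomorphic} if, for each $P\in X(k)$, the torsors $Z_\delta$ and $Z_{\delta'}$ are isomorphic over the annulus $D_P-B_P$ for some sufficiently large closed disc $B_P$.

\begin{lemma}\label{lem:reglue}
If $\delta$ and $\delta'$ are locally isomorphic, then $|E(\delta)|=|E(\delta')|$.
\end{lemma}

\begin{proof}
Homomorphisms $\Pi\to H$ classify pointed torsors. Hence $E(\delta)$ is the set of isomorphism classes of pairs $(Y,\iota)$, where $Y$ is an $H$-torsor on $\sX$ and $\iota$ is an isomorphism from its germ at $\xi$ to $Z_\delta$.

Since $E(\delta)$ and $E(\delta')$ are finite, we can choose $\Omega$ as in \eqref{eq:nbhd} over which $Z_\delta$, $Z_{\delta'}$, and all the isomorphisms $\iota$ are defined. As $\Omega$ is connected, an isomorphism over $\Omega$ is determined by its germ. Enlarging the discs $B_P$ for $P\in S$, we may also assume that there are isomorphisms $\alpha_P:Z_\delta\to Z_{\delta'}$ over $\Omega\cap D_P=D_P-B_P$.

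Now $\sX$ is covered by $\Omega$ and the disjoint open sets $D_P$ with $P\in S$. By gluing, an element of $E(\delta)$ is the same as a choice, for each $P\in S$, of an isomorphism class of pairs $(Y_P,\iota_P)$. Here $Y_P$ is an $H$-torsor on $D_P$, and $\iota_P:Y_P\to Z_\delta$ is an isomorphism over $D_P-B_P$. The same description holds for $\delta'$. Replacing $\iota_P$ by $\alpha_P\circ\iota_P$ gives a bijection $E(\delta)\to E(\delta')$.
\end{proof}

\subsection{Twisting by cocycles}
For a finite $\cG$-module $A$, let $Z^1_{\rm loc}(A)$ be the group of cocycles $\cG\to A$ whose restriction to every decomposition group at a closed point of $X$ is a coboundary.

\begin{lemma}\label{lem:euler}
If $|A|$ is prime to $p$, then $Z^1_{\rm loc}(A)$ is finite, of order divisible by $|A|^{2g-1}$.
\end{lemma}

\begin{proof}
Let $\mathcal F$ be the direct image of $A$ from the generic point to $X$, and put $h^i=|H^i(X,\mathcal F)|$. Since $k$ is algebraically closed, decomposition groups are inertia groups. So by the Leray spectral sequence, $H^1(X,\mathcal F)$ is the group of locally trivial classes in $H^1(\cG,A)$. There are $|A|/h^0$ coboundaries, and hence $|Z^1_{\rm loc}(A)|=|A|\,h^1/h^0$.

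Apply the Grothendieck--Ogg--Shafarevich formula \cite[V.2.12]{Mil} to the composition factors of $A$ on an open set where $A$ is unramified, and add the remaining stalks of $\mathcal F$. This gives
\[
\frac{h^1}{h^0h^2}=|A|^{2g-2}\prod_{P}|A:\mathcal F_P|\,s_P,
\]
where the positive integer $s_P$ is the contribution of the Swan conductors at $P$. Thus $h^1/h^0$ is an integer divisible by $|A|^{2g-2}$.
\end{proof}

Now let $\delta:\cD\to H$ be a homomorphism, and let $A\le H$ be an abelian subgroup normalized by $\delta(\cD)$ and centralized by $\delta(\cI)$. Conjugation through $\delta$ makes $A$ a $\cG$-module. For a cocycle $z:\cG\to A$, the product $z\delta:\sigma\mapsto z(\sigma)\delta(\sigma)$ is again a homomorphism $\cD\to H$.

\begin{lemma}\label{lem:twist}
If $z\in Z^1_{\rm loc}(A)$, then $z\delta$ and $\delta$ are locally isomorphic.
\end{lemma}

\begin{proof}
Choose a finite quotient $\Delta$ of $\cD$ through which $\delta$ and $z$ factor. It defines a $\Delta$-Galois cover $V\to\Omega$ of a neighborhood of $\xi$, with a single point $v$ over $\xi$. Fix $P\in X(k)$. For large $B_P$, the connected components of the preimage of $D_P-B_P$ correspond to the branches at $v$ lying over $P$.

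Let $V'$ be one such component, and let $\Delta'\le\Delta$ be its stabilizer. By fact (4), $\Delta'$ fixes a place above $P$ of the residue field of $\mathcal H(v)$. So its image modulo inertia lies in a decomposition group at $P$, and $z|_{\Delta'}$ is a coboundary. This means that $z\delta=a\delta a^{-1}$ on $\Delta'$ for some $a\in A$. Over $D_P-B_P$, the torsors $Z_\delta$ and $Z_{z\delta}$ are induced from the $\Delta'$-torsor $V'$ along these two conjugate homomorphisms. They are therefore isomorphic.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:D}}
By Lemma~\ref{lem:good},
\begin{equation}\label{eq:bad}
|\Hom(\Gamma_g,H)|-|\Hom(\pi_1(X),H)|=\sum_{\delta(\cI)\ne1}|E(\delta)|,
\end{equation}
where only finitely many terms are nonzero. For each nontrivial $p$-subgroup $Q$, choose an abelian subgroup as in the definition of $M$-twistability, and let $A_Q$ be its prime-to-$p$ part.

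If $Q=\delta(\cI)$ is nontrivial, then it is a $p$-group normalized by $\delta(\cD)$. We may therefore form the packet
\[
\{z\delta: z\in Z^1_{\rm loc}(A_Q)\}.
\]
All members of this packet have the same restriction to $\cI$. Since $A_Q$ is abelian, they also define the same module structure on $A_Q$. So the packets partition the index set of \eqref{eq:bad}. By Lemmas~\ref{lem:reglue} and~\ref{lem:twist}, $|E(\cdot)|$ is constant on each packet. By Lemma~\ref{lem:euler}, each packet has size divisible by $M^{2g-1}$. \qed

\section{Groups of Lie type}\label{sec:lie}

In this section $G=\bG(\F_q)$ is a group of Lie type of rank $n$, where $q$ is a power of a prime $\ell\ge5$ different from $p$. We view $G$ as the fixed group $\bG^F$ of a Frobenius map $F$ on $\bG(\ol\F_\ell)$. The words ``bounded'' and ``large'', and all implied constants, refer to quantities depending only on $n$. Until \S\ref{ss:proofA} we assume that $p$ is large and divides $|G|$. This forces $q$ to be large.

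\subsection{Intersections of maximal subgroups}\label{ss:max}
Let $\mu$ be the M\"obius function of the subgroup lattice of $G$. For any finitely generated discrete or profinite group $\pi$, we have
\begin{equation}\label{eq:hall}
|\Epi(\pi,G)|=\sum_{H\le G}\mu(H,G)\,|\Hom(\pi,H)|.
\end{equation}
Moreover $\mu(H,G)=0$ unless $H$ is an intersection of maximal subgroups \cite{Hall}. We regard $G$ as the empty intersection. Our aim is to apply Theorem~\ref{thm:D} to every term of \eqref{eq:hall}.

Let $\ol\bG$ be the adjoint group over $\ol\F_\ell$, viewed as a matrix group through a Chevalley basis of its Lie algebra. A bar denotes the image in $\ol\bG$. Let $\phi$ be the map raising matrix entries to the $\ell$th power. As $\ell\ge5$, every Frobenius map (Steinberg endomorphism) of $\ol\bG$ has the form $\alpha\phi^j$, where $j\ge1$ and $\alpha$ is an algebraic automorphism.

\begin{thm}[Larsen, Pink {\cite[Theorem 0.5]{LP}}]\label{thm:LP}
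For each simple root system there is a representation of the split adjoint group over $\Z$ with the following property. Let $J\le\ol\bG$ be a finite subgroup such that every $J$-invariant subspace of this representation over $\ol\F_\ell$ is $\ol\bG$-invariant. Then $[\ol\bG^\sigma,\ol\bG^\sigma]\le J\le\ol\bG^\sigma$ for some Frobenius map $\sigma$.
\end{thm}

Say that a subgroup of $\ol\bG$ is \emph{$D$-closed} if it is the zero set in $\ol\bG$ of polynomials of degree at most $D$ in the matrix entries. We fix a bounded $D\ge1$ such that stabilizers of subspaces in Theorem~\ref{thm:LP} are $D$-closed.

Algebraic automorphisms of $\ol\bG$ are given by matrix conjugation. So their fixed groups are $D$-closed, and the class of $D$-closed subgroups is stable under all maps $\alpha\phi^j$ with $j\in\Z$. It is also stable under arbitrary intersections. By B\'ezout's theorem, a $D$-closed subgroup has a bounded number of connected components.

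\begin{lemma}\label{lem:max}
Every maximal subgroup $H$ of $G$ contains $Z(G)$. Its image $\ol H$ is either $\ol G\cap\mathbf K$ with $\mathbf K$ a $D$-closed subgroup, or $\ol G\cap\ol\bG^\sigma$ with $\sigma$ a Frobenius map.
\end{lemma}

\begin{proof}
The first claim holds because $G$ is perfect.

Next, $\ol G$ lies in no proper $D$-closed subgroup. Otherwise, intersecting the translates of that subgroup by powers of $F$, we could take it to be $F$-stable. It would then have $O(q^{\dim\bG-1})$ points fixed by $F$, which is less than $|\ol G|$ for large $q$.

Suppose $\ol H$ lies in a proper $D$-closed subgroup $\mathbf K$. Then $\ol H=\ol G\cap\mathbf K$ by maximality. If there is no such $\mathbf K$, Theorem~\ref{thm:LP} gives $[\ol\bG^\sigma,\ol\bG^\sigma]\le\ol H\le\ol\bG^\sigma$. The perfect group $\ol G$ cannot lie in $\ol\bG^\sigma$, since it would then lie in $\ol H$. Hence $\ol H=\ol G\cap\ol\bG^\sigma$.
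\end{proof}

\begin{prop}\label{prop:twistable}
Every intersection $H$ of maximal subgroups of $G$ is $M(\ell)$-twistable.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:max}, $H$ is the preimage in $G$ of $\ol H=\ol G\cap\mathbf K\cap\bigcap_i\ol\bG^{\sigma_i}$, where $\mathbf K$ is $D$-closed. Let $\Sigma$ be the group of bijections of $\ol\bG$ generated by $F$ and the $\sigma_i$. It acts compatibly on $\bG$. Let $\Sigma_0$ be the kernel of the homomorphism $\Sigma\to\Z$ given by $\alpha\phi^j\mapsto j$. Choose $\sigma=\alpha\phi^j\in\Sigma$ such that $j\ge1$ generates the image. The subgroup
\[
\mathbf L:=\ol\bG^{\Sigma_0}\cap\bigcap_{\theta\in\Sigma}\theta(\mathbf K)
\]
is $D$-closed and $\Sigma$-stable, and
\begin{equation}\label{eq:L}
\ol H=\ol G\cap\mathbf L^\sigma .
\end{equation}

Let $Q\le H$ be a nontrivial $p$-subgroup. As $p>|Z(G)|$, it maps isomorphically onto $\ol Q$. Let $\mathbf Z$ be the center of $C_{\mathbf L}(\ol Q)$. This group is commutative, $D$-closed, and $\Sigma$-stable, and it contains $Z(\ol Q)\ne1$. Since $p\ne\ell$ and $p$ exceeds the number of components of $\mathbf Z$, the group $Z(\ol Q)$ lies in the unique maximal torus $\ol{\mathbf S}$ of $\mathbf Z$.

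Let $\mathbf S$ be the identity component of the preimage of $\ol{\mathbf S}$ in $\bG$, and put $A=\mathbf S^\sigma$. Both $\Sigma_0$ and $Q$ act trivially on $\ol{\mathbf S}$, and hence on the isogenous torus $\mathbf S$. In particular $A$ is fixed by all of $\Sigma$, so $A\le G$. By \eqref{eq:L} we get $A\le C_H(Q)$. By construction, $A$ is normalized by $N_H(Q)$.

It remains to see that $M(\ell)$ divides $|A|$. The tori $\mathbf S$ and $\ol{\mathbf S}$ are isogenous over $\F_{\ell^j}$. So $|A|=|\ol{\mathbf S}^\sigma|$ is a product of factors $\Phi_i(\ell^j)$ with $\deg\Phi_i\le n$. This product is divisible by $|Z(\ol Q)|$, so $p$ divides one of the factors $\Phi_i(\ell^j)$. Since $p$ is large, $p\nmid i$. Therefore $i$ is the order of $\ell^j$ modulo $p$, namely $e/\gcd(e,j)$. It follows that $\Phi_e(x)$ divides $\Phi_i(x^j)$ in $\Z[x]$, and so $\Phi_e(\ell)$ divides $|A|$.
\end{proof}

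Combining this with Theorem~\ref{thm:D} and \eqref{eq:hall} gives the following.

\begin{cor}\label{cor:epi}
For every curve $X$ of genus $g\ge2$ over $k$,
\[
|\Epi(\pi_1(X),G)|\equiv|\Epi(\Gamma_g,G)|\pmod{M(\ell)^{2g-1}}.
\]
\end{cor}

\subsection{The count in characteristic zero}
The Frobenius--Mednykh formula states that
\begin{equation}\label{eq:mednykh}
|\Hom(\Gamma_g,H)|=|H|\sum_{\psi\in\Irr(H)}\bigl(|H|/\psi(1)\bigr)^{\kappa}.
\end{equation}
Together with \eqref{eq:hall}, it expresses the number of surjections as a finite power sum:
\begin{equation}\label{eq:powersum}
|\Epi(\Gamma_g,G)|=\sum_{u\ge1}m_u\,u^\kappa,\qquad
m_u:=\sum_{H\le G}\mu(H,G)\,|H|\cdot\#\{\psi\in\Irr(H)\text{ of codegree }u\}.
\end{equation}
The integers $m_u$ do not depend on $g$. We need a term of this sum whose base $u$ is nearly coprime to $M(\ell)$.

Let $q^N$ be the order of a Sylow $\ell$-subgroup of $G$. Let $W$ be the Weyl group, acting on its reflection representation $V=\mathbb R^n$. Let $\tau\in\GL(V)$ be the diagram automorphism induced by $F$, and put $\chi_w(x)=\det(x-w\tau)$. The maximal torus of type $w$ has $\chi_w(q)$ rational points.

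\begin{prop}\label{prop:coefficient}
If $u$ is divisible by $q^N$, then
\[
m_u=|G|\bigl(\pm\beta_u\,q^n+O(q^{n-1})\bigr),\qquad\text{where}\quad
\beta_u:=\frac{\#\{w\in W:u=q^N\chi_w(q)\}}{|W|}.
\]
In particular, $m_u\ne0$ whenever $u=q^N\chi_w(q)$ for some $w\in W$.
\end{prop}

\begin{proof}
A subgroup contributing to $m_u$ contains a Sylow $\ell$-subgroup. By Tits's lemma \cite[(1.6)]{Sei}, a maximal subgroup containing a Sylow $\ell$-subgroup is parabolic. So only the conjugates of the standard parabolic subgroups $P_J$ contribute, where $J$ runs over the $\tau$-stable sets of simple roots. The group $P_J$ has $|G:P_J|$ conjugates. Also $\mu(P_J,G)=(-1)^{r(J)}$, where $r(J)$ is the number of $\tau$-orbits of simple roots outside $J$. Thus
\[
m_u=|G|\sum_J(-1)^{r(J)}a_J(u),
\]
where $a_J(u)$ is the number of irreducible characters of $P_J$ of codegree $u$. These characters have degree prime to $\ell$.

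We first count all irreducible characters of $P_J$ of degree prime to $\ell$. By the McKay equality \cite{CS}, a finite group has as many such characters as the normalizer of a Sylow $\ell$-subgroup. Here that normalizer is the Borel subgroup $U\rtimes T_0$. Its characters of degree prime to $\ell$ lie over linear characters of $U$, and each $T_0$-orbit of linear characters contributes the order of its stabilizer. The abelianization of $U$ is the product of the simple root groups, with one factor for each $\tau$-orbit. Hence the number of orbits is bounded, and the nontrivial ones have stabilizers of order $O(q^{n-1})$. The total is therefore $q^n+O(q^{n-1})$.

Next consider the Deligne--Lusztig characters $\pm R_T^\theta$ of the Levi quotient of $P_J$, with $\theta$ in general position. These are irreducible, and non-conjugate pairs $(T,\theta)$ give distinct characters \cite[Theorems 6.8, 7.1]{DL}. If $T$ has type $w\in W_J$, the inflation to $P_J$ has codegree $q^N\chi_w(q)$. All but $O(q^{n-1})$ characters of $T$ are in general position. So a twisted conjugacy class $\mathcal C\subset W_J$ accounts for $q^n|\mathcal C|/|W_J|+O(q^{n-1})$ characters. By the previous paragraph, these exhaust all but $O(q^{n-1})$ of the characters of degree prime to $\ell$. We conclude that
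\[
a_J(u)=\frac{\#\{w\in W_J:u=q^N\chi_w(q)\}}{|W_J|}\,q^n+O(q^{n-1}).
\]

Finally we evaluate the alternating sum, using Solomon's argument with the Coxeter fan. The fixed space of $w\tau$ is partitioned by the open faces that $w\tau$ stabilizes. Such a face has $\tau$-stable type $J$, and it meets the fixed space in an open cone of dimension $r(J)$. Taking Euler characteristics with compact support gives
\[
\sum_J(-1)^{r(J)}\#\{yW_J:y^{-1}w\tau y\in W_J\tau\}=(-1)^{\dim V^{w\tau}}.
\]
Sum this over all $w$ with $u=q^N\chi_w(q)$, and divide by $|W|$. Since $q$ is large, these $w$ all have the same polynomial $\chi_w$, so the sign on the right is constant. We obtain
\[
\sum_J(-1)^{r(J)}\frac{\#\{w\in W_J:u=q^N\chi_w(q)\}}{|W_J|}=\pm\beta_u .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:torus}
Let $d$ be the order of $q$ modulo $p$. Then $d$ is bounded, and there is $w\in W$ such that $x^N\chi_w(x)$ is coprime to $\Phi_d(x)$. For this $w$, the integer $\gcd(M(\ell),q^N\chi_w(q))$ is bounded.
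\end{lemma}

\begin{proof}
The formula for $|G|$ bounds $d$, since $p$ divides $|G|$. The representations $\bigwedge^iV$ have no $W$-invariants for $i>0$, so $\sum_w\chi_w(x)=|W|x^n$. Hence some $\chi_w$ is not divisible by $\Phi_d$. Write $q=\ell^f$. Then $\Phi_e(x)$ divides $\Phi_d(x^f)$, so $M(\ell)$ divides $\Phi_d(q)$. The greatest common divisor in question therefore divides the resultant of $\Phi_d$ and $x^N\chi_w$, which is nonzero and bounded.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}}\label{ss:proofA}
We use the following consequence of the Subspace Theorem.

\begin{thm}[Evertse {\cite[Theorem 2]{Eve}}]\label{thm:evertse}
Let $S$ be a finite set of places of $\Q$ containing $\infty$ and a prime $r$. Let $s\ge1$ and $\eta>0$. There is $C>0$ such that, for all integers $x_1,\dots,x_s$ with no vanishing nonempty subsum,
\[
|x_1+\dots+x_s|_r\prod_i\prod_{v\in S}|x_i|_v\ \ge\ C\,\bigl(\max_i|x_i|_r\bigr)\bigl(\max_i|x_i|\bigr)^{-\eta}.
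\]
\end{thm}

\begin{lemma}\label{lem:powersum}
Let $u_1,\dots,u_s$ be distinct positive integers with $u_1>1$, and let $b_1,\dots,b_s$ be nonzero integers. Let $M$ be a positive integer not dividing $u_1$. For all sufficiently large $\kappa$, every integer $y\equiv\sum_ib_iu_i^\kappa\pmod{M^\kappa}$ satisfies $|y|>2^{\kappa/2}$.
\end{lemma}

\begin{proof}
Choose a prime $r$ with $|M|_r\le|u_1|_r/r$. Let $S$ consist of $\infty$, $r$, and the primes dividing the $b_i$ and the $u_i$. Suppose that $|y|\le2^{\kappa/2}$.

Consider the terms $b_iu_i^\kappa$ with $u_i>1$, together with one further term. This is $-y$, plus $b_i$ if some $u_i=1$, and we omit it if it is zero. For large $\kappa$ no subsum vanishes, since each subsum has a dominant term. The sum of all the terms is divisible by $M^\kappa$. Theorem~\ref{thm:evertse} gives
\[
|M|_r^\kappa\,2^{\kappa/2}\ge C'\,|u_1|_r^\kappa\,(\max_iu_i)^{-\eta\kappa},
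\]
with $C'>0$ independent of $\kappa$. Since $r>\sqrt2$, this is impossible for small $\eta$ and large $\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Put $Z=Z(G)$. We show that for large $g$ there is a surjection $\pi_1(X)\to G$, and that the number of surjections onto $G/Z$ tends to infinity with $g$, uniformly in $X$. The statement about products follows, because surjections onto nonabelian simple groups with distinct kernels are jointly surjective.

If $p\nmid|G|$, both claims follow from Grothendieck's theorem. Indeed, $\Gamma_g$ surjects onto a free group of rank $g$, and $G$ is generated by two elements.

Suppose that $p$ divides $|G|$. Every subgroup with $\mu(H,G)\ne0$ contains $Z$, so every $u$ occurring in \eqref{eq:powersum} is divisible by $|Z|$. Put $M=M(\ell)/\gcd(M(\ell),|Z|)$. The group $\Hom(\pi_1(X),Z)$ has order $|Z|^{2g}$ and acts freely on $\Epi(\pi_1(X),G)$. So $y:=|\Epi(\pi_1(X),G)|/|Z|^\kappa$ is an integer. By Corollary~\ref{cor:epi},
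\[
y\equiv\sum_um_u\,(u/|Z|)^\kappa\pmod{M^\kappa}.
\]
Take $u=q^N\chi_w(q)$ with $w$ as in Lemma~\ref{lem:torus}. Then $m_u\ne0$ by Proposition~\ref{prop:coefficient}. If $c(n)$ is large enough, the hypothesis $M(\ell)>c(n)$ implies that $M\nmid u$.

By Lemma~\ref{lem:powersum}, $y>2^{g-1}$ for all $g$ beyond a bound that depends on $G$ and $p$ but not on $X$. Only finitely many $p$ divide $|G|$, so the bound can be taken to depend only on $G$. In particular $\pi_1(X)$ surjects onto $G$, and it has more than $2^{g-1}/|Z|^2$ surjections onto $G/Z$.
\end{proof}

\section{Curves of fixed genus}\label{sec:fixed}

We now fix $g$, take $q=\ell$ prime, and let $\ell$ grow. The bases $u$ in \eqref{eq:powersum} become values of polynomials in $\ell$. This allows us to replace the Subspace Theorem by a Wronskian argument, of the kind familiar from Pad\'e approximation.

\subsection{Codegrees are polynomial}
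Say that an algebraic group over $\F_\ell$ has \emph{complexity at most $D_1$} if it is a subgroup of $\GL_{D_1}$ cut out by equations of degree at most $D_1$.

\begin{lemma}\label{lem:codegree}
Given $D_1$, there are a finite set $\mathcal R$ of positive rational numbers and a finite set $\mathcal P\subset\Z[x]$ of monic polynomials with the following property. If $\ell$ is sufficiently large and $\mathbf H/\F_\ell$ has complexity at most $D_1$, then every codegree of $\mathbf H(\F_\ell)$ equals $\gamma h(\ell)$ for some $\gamma\in\mathcal R$ and $h\in\mathcal P$.
\end{lemma}

\begin{proof}
In this proof, ``bounded'' refers to $D_1$. Over any field of characteristic $0$, a linear algebraic group has an identity component, a Levi decomposition, an exponential map on its unipotent radical, and quotients by normal subgroups. By passing to an ultraproduct, the same constructions exist over $\F_\ell$ for all large $\ell$, and they have bounded complexity. We use them freely and argue by induction on $\dim\mathbf H$.

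Passing to the identity component changes codegrees by bounded integer factors, by Clifford theory. So we may assume that $\mathbf H$ is connected. Suppose first that $\mathbf H$ is reductive. By Lusztig's Jordan decomposition, its character degrees are the values at $\ell$ of polynomials from a finite list, each dividing the order polynomial of $\mathbf H$ in $\Q[x]$ \cite[\S\S2.3, 2.6]{GM}. This proves the lemma in that case.

Now suppose that the unipotent radical $\mathbf U$ is nontrivial, and let $\psi$ be an irreducible character. Let $\mathbf V\le\mathbf U$ be a nontrivial connected commutative subgroup, defined over $\F_\ell$ and normal in $\mathbf H$. A constituent of $\psi$ on $\mathbf V(\F_\ell)$ is given by a linear form $\lambda$ on the Lie algebra of $\mathbf V$.
\begin{itemize}
\item If $\mathbf H$ does not fix $\lambda$, then $\psi$ is induced from the stabilizer of $\lambda$, which has smaller dimension. Induction preserves codegrees.
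\item If $\mathbf H$ fixes $\lambda$ and $\ker\lambda\ne0$, then $\psi$ factors through the quotient by $\exp(\ker\lambda)$. This changes the codegree by a bounded power of $\ell$.
\end{itemize}
In both cases we are done by induction.

We may therefore assume that every such $\mathbf V$ is one-dimensional and central in $\mathbf H$, and that $\psi$ is nontrivial on it. Then the center of $\mathbf U$ is one-dimensional. Also $\mathbf U$ has nilpotency class at most $2$, since otherwise the penultimate nontrivial term of its lower central series would be commutative of dimension at least $2$. So $\mathbf U$ is a Heisenberg group of dimension $2a+1$ with $a\ge0$.

The irreducible representation of $\mathbf U(\F_\ell)$ lying under $\psi$ has dimension $\ell^a$. It extends to $\mathbf H(\F_\ell)$ by the Weil representation \cite{Ger}. Hence $\psi$ is the product of this extension and an irreducible character $\psi'$ of the reductive quotient. Its codegree is $\ell^{a+1}$ times that of $\psi'$.
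\end{proof}

\begin{cor}\label{cor:poly}
In the setting of \S\ref{ss:max}, suppose that $q=\ell$. There are $\mathcal R$, $\mathcal P$, and an integer $C_0$, depending only on $n$, such that every $u$ with $m_u\ne0$ has the form $\gamma h(\ell)$ with $\gamma\in\mathcal R$ and $h\in\mathcal P$, and such that $\sum_u|m_u|\le\ell^{C_0}$.
\end{cor}

\begin{proof}
When $q=\ell$, we may take $\sigma=F$ in \eqref{eq:L}. So every intersection $H$ of maximal subgroups is the group of $\F_\ell$-points of the preimage of $\mathbf L$ in $\bG$. This preimage has bounded complexity, and Lemma~\ref{lem:codegree} applies.

Moreover $\ol H=\ol G\cap\mathbf L$ is determined by the space of polynomials of degree at most $D$ vanishing on it. Hence chains of such subgroups have bounded length, and each subgroup is determined by a bounded number of its elements. There are therefore at most $|G|^{O(1)}$ chains. Since $\mu(H,G)$ is a signed count of these chains, the bound follows.
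\end{proof}

\subsection{A divisibility lemma}

\begin{lemma}\label{lem:wronskian}
Let $h_1,\dots,h_s\in\Z[x]$ be distinct monic polynomials, each coprime to a nonconstant $\Phi\in\Z[x]$. Let $C\ge0$ be an integer. There are positive integers $t$ and $\kappa_0$ with the following property. If $\kappa\ge\kappa_0$ and $\ell$ is sufficiently large in terms of $\kappa$, then the only $b\in\Z^s$ satisfying
\[
\max_i|b_i|\le\ell^C\qquad\text{and}\qquad\sum_ib_i\,h_i(\ell)^\kappa\equiv0\pmod{\Phi(\ell)^t}
\]
is $b=0$.
\end{lemma}

\begin{proof}
Consider the $R=s(C+1)$ functions $x^jh_i(x)^\kappa$ with $0\le j\le C$. Their Wronskian has the form
\[
\omega(\kappa,x)\prod_ih_i(x)^{(C+1)(\kappa-R)},
\]
where $\omega$ is a polynomial in both variables. For irrational $\kappa$, the functions $h_i^\kappa$ have distinct monodromy characters, so our $R$ functions are linearly independent. Hence $\omega\ne0$. Choose $\kappa_0$ such that $\omega(\kappa,\cdot)\ne0$ for all $\kappa\ge\kappa_0$, and put $t=R+\deg_x\omega$.

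Fix an integer $\kappa\ge\kappa_0$, and consider the free $\Q[x]$-module of rank $s$
\[
\Lambda=\Bigl\{(f_i)\in\Q[x]^s:\ \Phi^t\text{ divides }\sum_if_ih_i^\kappa\Bigr\}.
\]
Every nonzero element of $\Lambda$ has degree greater than $C$. Otherwise, a nontrivial linear combination of our $R$ functions would vanish to order $t$ at a root of $\Phi$. Then $\omega(\kappa,\cdot)$ would vanish there to order at least $t-R+1>\deg_x\omega$, which is impossible.

Choose a basis $v_1,\dots,v_s$ of $\Lambda$ for which the sum of the degrees is minimal. The leading coefficient vectors of this basis are linearly independent. So for large $\ell$, every nonzero integer combination of the vectors $v_i(\ell)$ has norm $\gg\ell^{C+1}$, with an implied constant independent of $\ell$.

It remains to show that a vector $b$ satisfying the congruence is a combination of the $v_i(\ell)$ with a denominator independent of $\ell$ and $b$. Let $\mathbf e_i$ be the standard basis vectors. Choose $y_i\in\Q[x]$ with $y_ih_1^\kappa\equiv h_i^\kappa\pmod{\Phi^t}$. Then $\Lambda$ also has the basis consisting of $\Phi^t\mathbf e_1$ and the $\mathbf e_i-y_i\mathbf e_1$ for $i\ge2$, and
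\[
b=\sum_{i\ge2}b_i\bigl(\mathbf e_i-y_i(\ell)\mathbf e_1\bigr)+\Bigl(b_1+\sum_{i\ge2}b_iy_i(\ell)\Bigr)\mathbf e_1.
\]
Since $h_1^\kappa$ is invertible modulo $\Phi^t$ in $\Q[x]$, the congruence shows that the last coefficient is $\Phi(\ell)^t$ times a rational number with a fixed denominator. The change of basis to the $v_i$ introduces one more fixed denominator. Thus $b\ne0$ implies $\max_i|b_i|\gg\ell^{C+1}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}}
Let $G$ have rank $n$ over $\F_\ell$, with $\ell\ne p$ large. If $p\nmid|G|$, Grothendieck's theorem applies. So assume that $p$ divides $|G|$. By Lemma~\ref{lem:torus}, the order $e=d$ is bounded in terms of $n$, and some polynomial $h_1=x^N\chi_w$ is coprime to $\Phi_e$.

Enlarge the sets in Corollary~\ref{cor:poly} so that $1\in\mathcal R$ and all the polynomials $x^N\chi_{w'}$ lie in $\mathcal P$. For large $\ell$ the numbers $\gamma h(\ell)$ are pairwise distinct. Setting $m_u=0$ for non-integral $u$, we can write
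\[
|\Epi(\Gamma_g,G)|=\sum_{h\in\mathcal P}b_h\,h(\ell)^\kappa,\qquad b_h:=\sum_{\gamma\in\mathcal R}m_{\gamma h(\ell)}\,\gamma^\kappa .
\]
The $b_h$ have a common denominator $N_0$ depending only on $n$ and $g$, and $|b_h|=O_{n,g}(\ell^{C_0})$. Every integer of the form $\gamma h_1(\ell)$ is divisible by $\ell^N$. So Proposition~\ref{prop:coefficient} shows that the term $\gamma=1$ dominates $b_{h_1}$. In particular, $b_{h_1}\ne0$ once $\ell$ is large in terms of $n$ and $g$.

Apply Lemma~\ref{lem:wronskian} with $\Phi=\Phi_e$ and $C=C_0+2$ to the members of $\mathcal P$ that are coprime to $\Phi_e$. There are finitely many possible $e$, so we obtain $t\ge2$ and $\kappa_0$ depending only on $n$. Choose $g(n)$ such that $2g(n)-2\ge\max(t,\kappa_0)$, and put $\varepsilon(n)=1/t$.

Let $g\ge g(n)$, write $\Phi_e(\ell)=p^aM(\ell)$, and assume that $p^a\le\ell^{1/t}$. Suppose that some curve $X$ of genus $g$ has no surjection $\pi_1(X)\to G$. By Corollary~\ref{cor:epi}, $M(\ell)^t$ divides $|\Epi(\Gamma_g,G)|$. Therefore
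\[
\sum_{h\text{ coprime to }\Phi_e}\bigl(N_0\,p^{at}\,b_h\bigr)\,h(\ell)^\kappa\equiv0\pmod{\Phi_e(\ell)^t}.
\]
For large $\ell$, the coefficients are integers of absolute value at most $\ell^{C_0+2}$, and they are not all zero. This contradicts Lemma~\ref{lem:wronskian}.

We may thus take $\mathcal E$ to consist of finitely many primes, together with those $\ell$ for which $\ell^{p-1}-1$ is divisible by a power of $p$ exceeding $\ell^{1/t}$. Primes of the second kind in $[T/2,T]$ lie in $p-1$ residue classes modulo the least power of $p$ exceeding $(T/2)^{1/t}$. Summing over dyadic intervals, there are $O(T^{1-1/t})$ of them up to $T$. \qed

\subsection{The case of $\SL_2$}
Let $G=\SL_2(\F_\ell)$ with $\ell\ge7$. Call a homomorphism to $G$ \emph{primitive} if its image lies in no Borel subgroup and in no normalizer of a Cartan subgroup. A primitive homomorphism is absolutely irreducible. So the group $\PGL_2(\F_\ell)$, which has order $|G|$, acts freely on the primitive homomorphisms $\pi\to G$. Let $\nu(\pi)$ be the number of orbits.

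We recall from Dickson's classification \cite{Dic} that the image of a primitive homomorphism is $G$ or one of the binary polyhedral groups $2A_4$, $2S_4$, $2A_5$. There are exactly $|G|/24$ subgroups of type $2A_4$, and at most $|G|/24$ of each of the other two types.

\begin{proof}[Proof of Theorem~\ref{thm:C}]
We may assume that $p$ divides $|G|$. Then $\ell-\epsilon=p^aM$ with $\epsilon=\pm1$, $a\ge1$, and $M=M(\ell)$. By hypothesis, $M>120^{2g}$.

The centralizer of a nontrivial $p$-subgroup $Q$ is a Cartan subgroup of order $\ell-\epsilon$. Any Borel subgroup or Cartan normalizer containing $Q$ contains this centralizer. So $G$ and all intersections of such subgroups are $M$-twistable. By Theorem~\ref{thm:D} and inclusion--exclusion, $M^3$ divides $|G|\bigl(\nu(\pi_1(X))-\nu(\Gamma_g)\bigr)$.

We have $|G|=\ell(\ell+\epsilon)p^aM$ and $\gcd(\ell+\epsilon,M)=2$. Using Lemma~\ref{lem:explicit} below, we obtain
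\begin{equation}\label{eq:sl2}
\nu(\pi_1(X))\equiv\nu(\Gamma_g)\equiv\nu_0:=\tfrac83\bigl(8^\kappa+4^\kappa-2^{\kappa+1}\bigr)\pmod{M/2}.
\end{equation}

Since $p\ge5$, every homomorphism $\Gamma_g\to2A_4$ factors through $\pi_1(X)$. The group $2A_4$ has three linear characters, so by \eqref{eq:mednykh} there are at least $3\cdot24^{2g-1}$ such homomorphisms. At most $8^{2g}+4\cdot6^{2g}$ of them fail to be surjective. Hence at least $24^{2g-1}$ are surjective, and
\[
\nu(\pi_1(X))\ge24^\kappa>\nu_0.
\]
If $G$ were not a quotient of $\pi_1(X)$, Dickson's classification would give $\nu(\pi_1(X))\le\frac3{24}\cdot120^{2g}<M/2$. Then $0<\nu(\pi_1(X))-\nu_0<M/2$, contradicting \eqref{eq:sl2}.
\end{proof}

\appendix
\section{Explicit calculations for $\SL_2$}

\subsection{Details for the Proof of Theorem~\ref{thm:C}}

\begin{lemma}\label{lem:explicit}
For fixed $g\ge2$, the number $\nu(\Gamma_g)$ is the value at $\ell$ of an even polynomial with coefficients in $\frac12\Z$. The value of this polynomial at $\pm1$ is $\frac83(8^\kappa+4^\kappa-2^{\kappa+1})$.
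\end{lemma}

\begin{proof}
We count homomorphisms $\Gamma_g\to G=\SL_2(\F_\ell)$ of various kinds. The quantities $\nu_1,\dots,\nu_5$ below are these counts divided by $|G|$.

\emph{All homomorphisms.} By \eqref{eq:mednykh} and the character table of $G$,
\[
\nu_1=(\ell^3-\ell)^\kappa+(\ell^2-1)^\kappa+\Bigl(\tfrac{\ell-3}2+2^{\kappa+1}\Bigr)(\ell^2-\ell)^\kappa+\Bigl(\tfrac{\ell-1}2+2^{\kappa+1}\Bigr)(\ell^2+\ell)^\kappa .
\]

\emph{Homomorphisms that are not absolutely irreducible.} Each of the $\ell+1$ Borel subgroups has $\ell-1$ linear characters and four characters of degree $(\ell-1)/2$. Sum \eqref{eq:mednykh} over the Borel subgroups. This counts each of the $4^g$ central homomorphisms $\ell+1$ times. It counts twice each of the $\frac{\ell(\ell+1)}2((\ell-1)^{2g}-4^g)$ noncentral homomorphisms to split Cartan subgroups. It omits the $\frac{\ell(\ell-1)}2((\ell+1)^{2g}-4^g)$ noncentral homomorphisms to nonsplit Cartan subgroups. After these corrections we get
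\[
\nu_2=(\ell-1)(\ell^2-\ell)^\kappa+4(2\ell)^\kappa-\tfrac12(\ell-1)^{\kappa+1}+\tfrac12(\ell+1)^{\kappa+1}.
\]

\emph{Homomorphisms to Cartan normalizers.} A Cartan subgroup of order $m=\ell\pm1$ has $|G|/(2m)$ conjugates. By \eqref{eq:mednykh}, there are $2(4^g-1)m^{\kappa+1}$ homomorphisms to its normalizer that do not land in the Cartan subgroup. Summing over all Cartan subgroups gives
\[
\nu_3=(4^g-1)\bigl((\ell-1)^\kappa+(\ell+1)^\kappa\bigr).
\]
To count each absolutely irreducible homomorphism once, we make two corrections. First, the abelian images counted here are the $m/2$ cyclic groups of order $4$ generated by elements outside the Cartan subgroup. They contribute
\[
\nu_4=\tfrac12(16^g-4^g).
\]
Second, a nonabelian image lies in a unique Cartan normalizer, unless it is one of the $|G|/24$ quaternion groups $Q_8$, each of which lies in three. The excess is
\[
\nu_5=\tfrac1{12}|\Epi(\Gamma_g,Q_8)|=\tfrac1{12}\bigl(32\cdot8^\kappa-40\cdot4^\kappa+8\cdot2^\kappa\bigr).
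\]

Thus $\nu(\Gamma_g)=\nu_1-\nu_2-\nu_3+\nu_4+\nu_5$. Since $\kappa$ is even, this expression is unchanged by $\ell\mapsto-\ell$. At $\ell=1$ we have $\nu_1-\nu_2-\nu_3=-2\cdot4^\kappa-4\cdot2^\kappa$. Adding $\nu_4=8\cdot4^\kappa-2\cdot2^\kappa$ and $\nu_5$ gives the stated value.
\end{proof}

\end{document}
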